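\documentclass[11pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Ha}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}

\begin{document}

\title[The energy identity with free boundary]{The energy identity for the heat flow of harmonic maps with free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the energy identity for the boundary Ginzburg--Landau approximation of the heat flow of harmonic maps with free boundary, in every dimension and for every closed target. At every time the concentration set is rectifiable, and the density of the concentrated energy is almost everywhere a finite sum of energies of half-harmonic circles. We also find the optimal dimension of the set where this identity fails. Das, Hyder and Sire had shown that concentration produces at least one such circle.
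\end{abstract}

\maketitle

\section{Introduction}

Sequences of harmonic maps can lose energy in the limit, and so can the Ginzburg--Landau approximations with which Chen and Struwe \cite{CS} constructed the harmonic map heat flow. The loss is recorded by a defect measure. Lin \cite{Lin} and Lin and Wang \cite{LW1,LW3} showed that this measure is rectifiable and that harmonic spheres split off when it is non-zero. The \emph{energy identity} is the stronger statement that its density equals the total energy of these spheres. On surfaces this is classical, see \cite{DT}. In higher dimensions it was proved for round targets by Lin and Rivi\`ere \cite{LR} and, for flows at almost every time, by Lin and Wang \cite{LW3}. General targets have been treated in the time independent case. There the identity is due to Naber and Valtorta \cite{NV} for stationary maps and to Li \cite{Li1} for their Ginzburg--Landau approximation. For stationary maps it also follows from the recent Hessian estimates \cite{DWW,Li2}.

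The half-harmonic maps of Da Lio and Rivi\`ere \cite{DR} lead to a boundary version of this theory. Their harmonic extensions are harmonic maps with free boundary, and Millot and Sire \cite{MS} studied their approximation by a boundary Ginzburg--Landau energy. The associated flow was constructed by Hyder, Segatti, Sire and Wang \cite{HSSW}. On surfaces, an energy identity at a free boundary was proved by Jost, Liu and Zhu \cite{JLZ}.

Das, Hyder and Sire \cite{DHS} began the blow-up analysis of this flow on $\R^{m+1}_+$. For $m=1$ they extract a bubble whenever there is concentration, and they prove energy identities at isolated concentration points. For $m\ge2$ they extract one bubble if the defect measure is non-zero, or if the concentration set has parabolic dimension greater than $m-1$. We show here that bubbles account for all of the defect measure.

\subsection{The Set Up}
Let $m\geq1$ and $H=\R^m\times(0,\infty)$, with points $X=(x,y)$. Let $N\subset\R^L$ be a closed submanifold. Let $F\ge0$ be a smooth function on $\R^L$ which vanishes exactly on $N$ and equals $\dist^2(\cdot,N)$ near $N$. For the unit sphere we also allow $F(p)=\frac14(1-|p|^2)^2$. We consider the system
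\begin{equation}\label{GL}
\partial_tV=\Delta V\quad\text{in }H,\qquad \partial_yV=\kappa\,(\nabla F)(V)\quad\text{on }\partial H,
\end{equation}
where $\kappa=\varepsilon^{-2}$, and its energy measures
\[
\mu_V^t=\tfrac12|\nabla V(\cdot,t)|^2dX+\kappa F(V(\cdot,t))\,\Ha^m\lfloor\partial H,\qquad \mu_V=\mu_V^t\,dt .
\]
We allow $\kappa=\infty$. The boundary condition then reads $V\in N$, $\partial_yV\perp T_VN$, and the term $\kappa F$ is zero.

Let $U_k$ be smooth solutions on $\overline H\times(0,\infty)$, with $\kappa_k\to\infty$, such that
\begin{equation}\label{hyp}
|U_k|\le M,\qquad \sup_k\mu_{U_k}(\mathcal K)<\infty\quad\text{for every compact set }\mathcal K .
\end{equation}
These bounds follow from those assumed in \cite{DHS}. As recalled in Section \ref{prel}, along a subsequence $U_k\rightharpoonup U$ in $H^1_{loc}$, $\mu^t_{U_k}\rightharpoonup\mu^t$ for every $t$, and
\[
\mu_{U_k}\rightharpoonup\mu=\tfrac12|\nabla U|^2dXdt+\nu,\qquad |\partial_tU_k|^2dXdt\rightharpoonup\tilde\eta=|\partial_tU|^2dXdt+\eta .
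\]
The one-sided limits $\mu^{t\pm}$ exist, and they equal $\mu^t$ except at countably many times. For $Z_0=(X_0,t_0)$ with $X_0\in\partial H$, put
\[
\G_{Z_0}(X,t)=\frac{e^{-|X-X_0|^2/4(t_0-t)}}{(4\pi(t_0-t))^{(m-1)/2}},\qquad \Theta(Z_0)=\lim_{t\uparrow t_0}\int\phi^2\G_{Z_0}\,d\mu^t,
\]
where $\phi$ is a cut-off equal to $1$ near $X_0$. With this normalization a static $(m-1)$-plane of multiplicity $\theta$ has density $\theta$. The concentration set is $\Sigma=\{\Theta>0\}$, with time slices $\Sigma^t$. It is the set studied in \cite{DHS}.

A \emph{bubble} is a non-constant, bounded, smooth map $\omega:\overline{\R^2_+}\to\R^L$ with
\[
\Delta\omega=0,\qquad \omega\in N\ \text{ and }\ \partial_y\omega\perp T_\omega N\ \text{ on }\partial\R^2_+,\qquad E(\omega)=\tfrac12\int|\nabla\omega|^2<\infty .
\]

\begin{defn}\label{split}
A number $\theta\ge0$ \emph{splits into bubbles at} $(X,t)$ if, along a subsequence, there are a unit vector $e\in\partial H$, points $(X_k,t_k)\to(X,t)$ with $X_k\in\partial H$, bubbles $\omega_1,\dots,\omega_J$, and numbers $a^j_k\to0$ and $0<\lambda^j_k\to0$, with the following properties.
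\begin{enumerate}
\item[(a)] $U_k\big(X_k+a^j_ke+\lambda^j_kY,\,t_k+(\lambda_k^j)^2s\big)\to\omega_j(Y\cdot e,Y_{m+1})$, smoothly in $H\times\R$ and weakly in $H^1_{loc}(\overline H\times\R)$. For $j=1$ the convergence is strong.
\item[(b)] $\lambda^i_k/\lambda^j_k+\lambda^j_k/\lambda^i_k+|a^i_k-a^j_k|/(\lambda^i_k+\lambda^j_k)\to\infty$ for $i\ne j$.
\item[(c)] $\theta=\sum_{j=1}^JE(\omega_j)$. The sum is empty if $\theta=0$.
\end{enumerate}
\end{defn}
Thus the bubbles occur at the same time and in the same two-dimensional slice, and none is counted twice.

\subsection{Main Results}

\begin{thm}\label{main}
Let $m\ge1$, let $N$ be any closed manifold, and assume \eqref{hyp}. The following hold for every $t>0$.
\begin{enumerate}
\item[(i)] The set $\Sigma^t$ is countably $(m-1)$-rectifiable, with locally finite $\Ha^{m-1}$ measure, and
\[
\mu^{t\pm}=\tfrac12|\nabla U(\cdot,t)|^2dX+\theta^\pm\,\Ha^{m-1}\lfloor\Sigma^t,\qquad 0\le\theta^+\le\theta^-=\Theta(\cdot,t).
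\]
\item[(ii)] For $\Ha^{m-1}$-almost every $X\in\Sigma^t$, both $\theta^-(X)$ and $\theta^+(X)$ split into bubbles at $(X,t)$.
\item[(iii)] The restriction of $\eta$ to time $t$ is $(\theta^--\theta^+)\,\Ha^{m-1}\lfloor\Sigma^t$.
\end{enumerate}
In particular $\nu=\Theta\,\Ha^{m-1}\lfloor\Sigma^t\,dt$, and $\Theta$ splits into bubbles $\nu$-almost everywhere.
\end{thm}

This strengthens Theorems 1.1 and 1.4 of \cite{DHS}. For $m=1$, part (ii) holds at every point of $\Sigma$. It therefore gives the forward and reverse energy formulas of \cite[Theorems 1.2 and 1.3]{DHS} without assuming that the point is isolated, the bubbles now being limits of rescalings of $U_k$. For $m\ge2$ we are not aware of an earlier energy identity for \eqref{GL}, or of one for a harmonic map flow into a general target. For the classical flow, rectifiability of all time slices was proved in \cite{FWWZ} by a different method.

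The second theorem locates the exceptional points. Its second part strengthens \cite[Theorem 1.5]{DHS}.

\begin{thm}\label{sharp}
Let $m\ge2$ and assume \eqref{hyp}.
\begin{enumerate}
\item[(i)] For every $t>0$, the set of $X\in\Sigma^t$ at which $\Theta(X,t)$ does not split into bubbles has Hausdorff dimension at most $m-2$.
\item[(ii)] For all $Z\in\Sigma$ outside a set of parabolic Hausdorff dimension at most $m-1$, the number $2\Theta(Z)$ is a non-empty finite sum of energies of bubbles, repetitions allowed. These bubbles are limits of rescalings of $U_k$ at $Z$, followed for at most one of them by a conformal change of variables.
\item[(iii)] The bound in (i) is attained for $N=\Sp^1$. The bound in (ii) is attained for $N=\Sp^2$ and $m\geq3$.
\end{enumerate}
\end{thm}

A bubble into the unit sphere is a finite branched cover of an equatorial disc \cite{FS,MS}, so its energy is a positive multiple of $\pi$. This gives the following integrality statement.

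\begin{cor}
If $N=\Sp^{L-1}$, then for every $t$ the densities $\theta^\pm/\pi$ are integers $\Ha^{m-1}$-almost everywhere on $\Sigma^t$.
\end{cor}

The main task is to show that no energy remains in the necks between bubbles. Following \cite{NV}, we approximate the concentration set by a graph and separate the tangential, angular and radial energies. The radial energy is the hard part. We bound it by a normal dilation about a fixed plane, a variation also used in \cite{NV,DWW}. The new step is to spread this dilation over $\log K$ scales. After summing over positions and scales, the neck energy is counted $\log K$ times. The errors stay bounded independently of $K$, except for one term, which is small by the square function estimate of Dorronsoro \cite{Do}. For this reason the graph only needs a small Lipschitz constant, and it does not have to solve an equation. We make no claim about the oscillation of the maps on necks.

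\subsection{Notations and Conventions}
\begin{itemize}
\item A \emph{solution} is a smooth solution of \eqref{GL} with $|V|\le M$. Rescaling parabolically by $\lambda$ about a boundary point replaces $\kappa$ by $\lambda\kappa$. Constants $C$ depend on $m$, $F$, $M$ and, where relevant, on local energy bounds.
\item Balls $B_r(X)$ are taken in $\overline H$, and $Q_r(X,t)=B_r(X)\times(t-r^2,t]$. Convergence in $C^1_{loc}$ refers to the maps and their spatial gradients, up to $\partial H$.
\item We write $X=(x',z)\in\R^{m-1}\times\overline{\R^2_+}$, and $\nabla'$ for the gradient in $x'$. For $m=1$, $\R^0$ is a point with the counting measure. We put $D_r(a)=\{z\in\overline{\R^2_+}:|z-(a,0)|<r\}$ and $D_r=D_r(0)$.
\item Points $p=(x',t)$ carry the metric $d(p,\hat p)=\max\{|x'-\hat x'|,|t-\hat t|^{1/2}\}$, with balls $P_r(p)$ and $P_r=P_r(0)$. The \emph{rescaling at $(p,a)$ by $\lambda$} is the one centred at $((x',a,0),t)$.
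\item $|\sigma|$ is the total mass of a measure $\sigma$. A parameter tends to its limit \emph{slowly} if it is chosen by a diagonal argument.
\end{itemize}

\section{Preliminary Results and Regularity Estimates}\label{prel}

The results of this section are local versions of estimates in \cite{HSSW,DHS}. We prove them in the form needed below.

Let $V$ be a solution. Let $\phi$ and $\xi$ be a compactly supported function and vector field on $\overline H$, with $\xi$ tangent to $\partial H$. Multiplying \eqref{GL} by $\phi V_t$ and by $\partial_\xi V$ gives
\begin{gather}
\frac d{dt}\int\phi\,d\mu^t_V=-\int\phi|V_t|^2-\int V_t\cdot\partial_{\nabla\phi}V,\label{E}\\
\int\Big(\tfrac12|\nabla V|^2\dv\xi-\partial_i\xi_j\,\partial_iV\cdot\partial_jV\Big)+\kappa\int_{\partial H}F(V)\dv_x\xi=\int V_t\cdot\partial_\xi V.\label{S}
\end{gather}
In particular,
\begin{equation}\label{LE}
\frac d{dt}\int\phi^2d\mu^t_V+\frac12\int\phi^2|V_t|^2\le4\int|\nabla\phi|^2d\mu^t_V .
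\end{equation}
Under \eqref{hyp}, the measures $\mu^t_{U_k}$ and $|\partial_tU_k|^2dXdt$ are therefore locally bounded, and $t\mapsto\int\phi\,d\mu^t_{U_k}$ has locally bounded variation, uniformly in $k$. Helly's theorem gives the convergences stated in the introduction.

\begin{lem}[Monotonicity]\label{mono}
Let $X_0\in\partial H$, $\G=\G_{(X_0,t_0)}$ and $\tau=t_0-t>0$. Then
\begin{multline*}
\frac d{dt}\int\phi^2\G\,d\mu_V^t+\int\phi^2\G\,\frac{|(X-X_0)\cdot\nabla V-2\tau V_t|^2}{8\tau^2}+\frac\kappa{2\tau}\int_{\partial H}\phi^2\G F(V)\\
\le C\int\big(|\nabla\phi|^2\G+|\nabla\phi||\nabla\G|\big)\,d\mu^t_V .
\end{multline*}
Consequently, for $Z_0=(X_0,t_0)$, $(X,t)\in Q_{R/2}(Z_0)$ with $X\in\partial H$, and $r\le R/4$,
\begin{equation}\label{Morrey}
r^{1-m}\mu^t_V(B_r(X))\le CR^{-m-1}\mu_V(Q_R(Z_0)).
\end{equation}
\end{lem}

\begin{proof}
Put $b=\nabla\log\G$. Then $\nabla^2\G=\G\,(b\otimes b-I/2\tau)$ and $\G_t+\Delta\G=-\G/\tau$. On $\partial H$ we have $\G_t+\Delta_x\G=-\G/2\tau$. Combining \eqref{E} for the function $\phi^2\G$ with \eqref{S} for $\xi=\phi^2\nabla\G$, we get
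\begin{multline*}
\frac d{dt}\int\phi^2\G\,d\mu^t_V+\int\phi^2\G|V_t+\partial_bV|^2+\frac\kappa{2\tau}\int_{\partial H}\phi^2\G F(V)\\
=\int\nabla\phi^2\cdot\nabla\G\,d\mu_V^t-\int\G\,(V_t+\partial_bV)\cdot\partial_{\nabla\phi^2}V .
\end{multline*}
Young's inequality gives the first claim. For \eqref{Morrey}, use the centre $(X,t+r^2)$ and a cut-off at scale $R$, and integrate from a suitable time in $(t_0-R^2,t_0-R^2/2)$.
\end{proof}

Let $\Pi$ be the nearest point projection onto $N$. Put $W(p)=p-\Pi(p)$ if $F=\dist^2(\cdot,N)$ near $N$, and $W(p)=1-|p|^{-2}$ for the quartic potential. Near $N$ the map $(\Pi,W)$ is an immersion, $|W|^2$ is comparable to $F$, and $D\Pi\,\nabla F=0$, $DW\,\nabla F=2W$. Hence, wherever $V$ is close to $N$, the maps $v=\Pi(V)$ and $w=W(V)$ satisfy
\begin{equation}\label{vw}
|(\partial_t-\Delta)(v,w)|\le C|\nabla V|^2,\qquad \partial_yv=0\ \text{ and }\ \partial_yw=2\kappa w\ \text{ on }\partial H .
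\end{equation}
For $\kappa=\infty$ the last condition means $w=0$.

\begin{lem}[Small energy regularity]\label{reg}
\leavevmode
\begin{enumerate}
\item[(a)] Let $V_k$ be solutions on $Q_1$ with bounded energy and with parameters $\kappa_k\to\kappa\in[0,\infty]$. Assume that $\kappa<\infty$ or that $\sup|\nabla V_k|$ is bounded. Then a subsequence converges in $C^1_{loc}$ to a solution with parameter $\kappa$. If $\kappa=\infty$, then $\kappa_kF(V_k)\to0$ locally uniformly on $\partial H$.
\item[(b)] There is $\epsilon_0=\epsilon_0(m,F,M)>0$ such that $\mu_V(Q_R)\le\epsilon_0R^{m+1}$ implies $|\nabla V|\le C/R$ on $Q_{R/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $\kappa<\infty$, the Neumann data are bounded and linear theory applies. Let $\kappa=\infty$. The gradient bound and the heat equation make the $V_k$ equicontinuous, and $\int_{\partial H}F(V_k)\to0$. So $V_k$ is close to $N$ on a fixed strip along $\partial H$, where \eqref{vw} holds with bounded right hand side.

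Multiply $v$ and $w$ by a cut-off with vanishing normal derivative. The solution of $(\partial_t-\Delta)u=f$, $\partial_yu=hu$ with zero initial data is the heat potential of the extension
\[
f(x,-y,t)=f(x,y,t)-2\int_0^yhe^{-hs}f(x,y-s,t)\,ds\qquad(y>0).
\]
This extension is bounded by $3\|f\|_\infty$ for every $h\in[0,\infty]$, the case $h=\infty$ being odd reflection. Thus $\nabla v$ and $\nabla w$, and with them $\nabla V_k$, are locally bounded in a H\"older space. Moreover $|w|\le C/\kappa_k$ on $\partial H$, so $\kappa_kF(V_k)\le C/\kappa_k$. The limit satisfies \eqref{vw} with Neumann and Dirichlet conditions and is smooth by Schauder theory.

(b) Otherwise there are solutions with $\mu_{V_k}(Q_1)\to0$ and $\sup_{Q_{1/4}}|\nabla V_k|\to\infty$. The usual point selection gives $Z_k\in Q_{1/2}$ and $\lambda_k=|\nabla V_k(Z_k)|^{-1}\to0$ such that $|\nabla V_k|\le2/\lambda_k$ on $Q_{R_k\lambda_k}(Z_k)$, with $R_k\to\infty$. By interior estimates $Z_k$ is within $C\lambda_k$ of $\partial H$. Rescale by $\lambda_k$ about its projection to $\partial H$. By (a) the limit is non-constant, while by \eqref{Morrey} it has zero energy.
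\end{proof}

By Lemma \ref{mono}, the function $t\mapsto\int\phi^2\G_{Z_0}d\mu^t+C(t_0-t)$ is non-increasing, with $C$ locally uniform in $Z_0$. So $\Theta$ is well defined and upper semicontinuous. If $\Theta(Z_0)$ is small, then so are the Gaussian integrals at small scales about nearby points, and Lemma \ref{reg} applies to $U_k$ near $Z_0$. Hence $\Sigma$ is closed, $\Theta$ has a positive lower bound on $\Sigma$, and $U_k\to U$ in $C^1_{loc}$ off $\Sigma$. Moreover,
\begin{equation}\label{off}
\mu^{t\pm}=\tfrac12|\nabla U(\cdot,t)|^2dX\quad\text{on }\overline H\setminus\Sigma^t .
\end{equation}

Besides the density theorems of \cite[2.10.19]{Fe}, we use the following two known results.
\begin{itemize}
\item A bounded harmonic map of finite energy on a half disc, which is smooth and satisfies the free boundary condition away from one boundary point, extends smoothly to that point \cite{JLZ,Sch}.
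\item (Preiss \cite{Pr}) If $\lim_{r\to0}r^{-n}\sigma(B_r(X))$ exists in $(0,\infty)$ for $\sigma$-almost every $X$, then the Radon measure $\sigma$ is $n$-rectifiable.
\end{itemize}

\section{Blow Up Analysis}

\begin{defn}
A sequence of solutions $V_k$, with arbitrary parameters $\kappa_k$ and with domains exhausting $\overline H\times\R$, is \emph{flat} if the following hold.
\begin{enumerate}
\item[(F1)] There is $\Lambda$ such that, for each $R$ and all large $k$, $\mu_{V_k}^t(B_r(X))\le\Lambda r^{m-1}$ whenever $X\in\partial H$ and $|X|,|t|,r\le R$.
\item[(F2)] $\nabla'V_k\to0$ and $\partial_tV_k\to0$ in $L^2_{loc}(\overline H\times\R)$.
\end{enumerate}
\end{defn}

We shall use \eqref{S} with $\xi=\phi e_i$, $i\le m-1$, in the form
\begin{equation}\label{transl}
\int\partial_i\phi\,d\mu^t_V=\int\partial_iV\cdot(\partial_{\nabla\phi}V+\phi V_t).
\end{equation}

\begin{lem}\label{profile}
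There is $\epsilon_1=\epsilon_1(m,F,M)>0$ such that every flat sequence has a subsequence with the following properties.
\begin{enumerate}
\item[(i)] $\mu^t_{V_k}\rightharpoonup\Ha^{m-1}\times\sigma$ for all $t$, where the finite measure $\sigma$, called the \emph{profile}, has the form
\[
\sigma=\tfrac12|\nabla\omega|^2dz+\sum_i\theta_i\delta_{z_i},\qquad z_i\in\partial\R^2_+,\quad\theta_i\ge\epsilon_1 .
\]
Here $\omega$ is a constant or a bubble with $E(\omega)\ge\epsilon_1$. Away from the planes $\{z=z_i\}$ we have $V_k\to\omega(z)$ in $C^1_{loc}$ and $\kappa_kF(V_k)\to0$. If $\sigma\ne0$, then $\kappa_k\to\infty$ and $\omega(\partial\R^2_+)\subset N$.
\item[(ii)] Let $p_k$ be bounded, $a_k\to a$ and $\lambda_k\to0$. If the rescalings at $(p_k,a_k)$ by $\lambda_k$ are flat with profile $\hat\sigma$, then $|\hat\sigma|\le\sigma(\{(a,0)\})$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By \eqref{E}, \eqref{transl} and (F2), the limit measure is independent of $t$ and invariant in $x'$. By (F1), $\sigma$ is finite. Pass to a subsequence with $\kappa_k\to\kappa$.

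If $\kappa<\infty$, Lemma \ref{reg}(a) gives a limit $\omega(z)$ of finite energy. Apply \eqref{S} in two dimensions with $\xi=\phi(z/R)z$ and let $R\to\infty$. This gives $\kappa F(\omega)=0$ on the boundary, as in the appendix of \cite{DHS}. Then $\omega$ is a bounded harmonic function with zero Neumann data. So it is constant and $\sigma=0$.

If $\kappa=\infty$, Lemma \ref{reg} gives the stated convergence away from the atoms of mass at least $\epsilon_1$, and the singularities of $\omega$ are removable. If $E(\omega)<\epsilon_1$, then Lemma \ref{reg}(b), applied to $\omega$ with $R\to\infty$, shows that $\omega$ is constant.

(ii) Apply Lemma \ref{mono}, centred at the rescaling point, between the scales $A\lambda_k$ and $r$. In the limit,
\[
\int e^{-|z|^2/4A^2}d\hat\sigma\le\int e^{-|z-(a,0)|^2/4r^2}d\sigma+Cr^2 .
\]
Let $A\to\infty$ and $r\to0$.
\end{proof}

For $p=(x',t)$, let $\mu_k^p$ be the energy measure of $V_k$ on the slice $\{p\}\times\overline{\R^2_+}$, so that $\mu_{V_k}=\mu^p_k\,dp$.

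\begin{lem}\label{good}
Let $(V_k)$ be flat with profile $\theta\delta_0$, and let $0<b<\theta$.
\begin{enumerate}
\item[(i)] $\mu^p_k(D_1)\to\theta$ in $L^1(P_1)$.
\item[(ii)] There are Borel sets $G_k\subset P_1$ with $|P_1\setminus G_k|\to0$ such that the rescalings at $(p_k,a_k)$ by $\lambda_k$ are flat whenever $p_k\in G_k$, $|a_k|\le2$ and $\lambda_k\le2$.
\item[(iii)] Let $r_k(p)$ be the least $r>0$ such that
\[
\max_{|a|\le1}\ |P_r|^{-1}\mu_{V_k}\big(P_r(p)\times D_r(a)\big)=b,
\]
and let $\gamma_k(p)$ be a maximizing $a$. Then $\sup_{G_k}(r_k+|\gamma_k|)\to0$. If $p_k\in G_k$, any profile of the rescalings at $(p_k,\gamma_k(p_k))$ by $r_k(p_k)$ gives mass at least $b$ to $\overline{D_1}$ and has no atom of mass greater than $b$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $m=1$ this is immediate. Let $m\ge2$ and $f_k(p)=\int\chi\,d\mu^p_k$, where $\chi(z)$ is a cut-off equal to $1$ on $D_1$. By \eqref{transl} and (F2), $\nabla'f_k=\dv A_k+b_k$ with $A_k,b_k\to0$ in $L^1_{loc}(dx'dt)$. Along subsequences, Lemma \ref{const} applies for almost every $t$. We conclude by dominated convergence in $t$, since the energy outside $D_1$ tends to zero locally.

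(ii) Let $h_k(p)=\int_{D_{10}}(|\nabla'V_k|^2+|\partial_tV_k|^2)\,dz$ on $P_{10}$. Let $G_k$ be the set where the parabolic maximal function of $h_k$ is at most $\|h_k\|_{L^1}^{1/2}$. The weak $L^1$ inequality gives $|P_1\setminus G_k|\to0$. Since $|P_r|=cr^{m+1}$, the rescalings satisfy (F2). They inherit (F1).

(iii) The displayed maximum is continuous in $(p,r)$. It tends to $0$ as $r\to0$ for fixed $k$, and to $\theta$ as $k\to\infty$ for fixed $r$, uniformly in $p\in P_1$. So $r_k$ is well defined and Borel, and $\sup r_k\to0$. The lower bound for the profile on $\overline{D_1}$ follows from the definition. By Lemma \ref{profile}(ii) it forces $\gamma_k(p_k)\to0$. Finally, the minimality of $r_k$ bounds the mass of every $D_{1/2}(a)$ by $b$.
\end{proof}

The next lemma is the central estimate. It concerns one solution at one time.

\begin{lem}[Neck estimate]\label{neck}
For every $K\ge100$ there is $\alpha_K>0$ such that the following holds for $0<\alpha\le\alpha_K$. Let $V$ be a solution on $B_{10}$, considered at a fixed time $t$. Let $g:\R^{m-1}\to\R$ be $\alpha$-Lipschitz with $|g(0)|\le1$, and put $\rho(X)=|z-(g(x'),0)|$. Let $G\subset\{|x'|<1\}$ and $\varrho:G\to(0,\infty)$ be Borel. Assume that, whenever $c\in G$ and $\varrho(c)<s<1$,
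\begin{equation}\label{small}
\kappa s\ge K,\qquad s|\nabla V|+\dist(V,N)\le\alpha\quad\text{on }\Big\{|x'-c|<3s,\ \frac s{2K}<\rho<2s\Big\}.
\end{equation}
Then there is $G'\subset G$ with $|G\setminus G'|\le C\alpha$ and
\[
\mu^t_V\Big(\Big\{x'\in G',\ \varrho(x')\le\rho\le\frac1K\Big\}\Big)\le\frac C{\log K}\Big(\mu^t_V(B_{10})+\int_{B_{10}}|V_t|^2\Big)+C\int_{B_{10}}|\nabla'V|^2 .
\]
The constant $C$ is independent of $K$.
\end{lem}

\begin{proof}
Take the affine functions $\ell_{c,s}$ and the square function $S$ from Lemma \ref{dor}, and put $G'=G\cap\{S\le\alpha\}$. Then $|G\setminus G'|\le C\alpha$. Let
\[
\mathcal R=\{(c,s):\ \text{there is }c_0\in G'\text{ with }|c-c_0|<s\text{ and }\varrho(c_0)<s<1\}.
\]

\noindent\underline{Step 1: A fixed cylinder.} Fix $(c,s)\in\mathcal R$ and write $\ell=\ell_{c,s}$. By a rigid motion of $\partial H$, choose coordinates $(\tilde x',\tilde z)$ centred at $(c,\ell(c),0)$ in which the graph of $\ell$ is $\{\tilde z=0\}$. Let $(\tilde\rho,\vartheta)$ be polar coordinates for $\tilde z$, with $0\le\vartheta\le\pi$. Put
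\[
\mathcal C=\{|\tilde x'|<s,\ \tilde\rho<s\},\qquad\mathcal A=\mathcal C\cap\{\tilde\rho>s/K\}.
\]
On $\mathcal C$ we have
\[
|\tilde x'-(x'-c)|+|\tilde\rho-\rho|\le C\alpha s,\qquad\tilde\rho\le\rho+|g-\ell|(x'),\qquad|\tilde\nabla'V|\le|\nabla'V|+C\alpha|\nabla V| .
\]
If $\alpha_K$ is small, then $\mathcal C\subset\{|x'-c|<2s,\ \rho<2s\}$. Also \eqref{small} holds on $\mathcal A$, where $\tilde\rho\le2\rho$ and $\kappa\tilde\rho\ge1$.

Let $\phi(\tilde x')$ be a cut-off for $\{|\tilde x'|<s\}$, equal to $1$ on $\{|\tilde x'|\le s/2\}$, with $|\nabla\phi|\le C/s$. Let $\zeta(\tilde\rho)$ be a cut-off for $(s/K,s)$, equal to $1$ on $[2s/K,s/2]$, with $|\tilde\rho\zeta'|\le C$. Put $\psi=\phi\zeta$. We claim that
\begin{equation}\label{local}
\int\psi^2d\mu^t_V\le C\mathcal E,\qquad
\mathcal E=\int_{\mathcal C}q\,d\mu^t_V+s\int_{\mathcal C}|V_t|^2+\int_{\mathcal A}|\nabla'V|^2,
\end{equation}
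where
\[
q=\frac\rho s+s+\mathbf 1_{\{s/2K<\rho<3s/K\}}+\alpha\mathbf 1_{\mathcal A}+\log K\,\frac{|g-\ell|^2(x')}{s^2}.
\]
The tangential part $\int\psi^2|\tilde\nabla'V|^2$ is at most $C\mathcal E$ by the last inequality above. It remains to bound the angular, potential and radial parts.

\smallskip
\noindent\underline{Step 2: Angular and potential energy.} On $\mathcal A$ use the maps $v,w$ of \eqref{vw}. Let $\bar v(\tilde x',\tilde\rho)$ be the mean of $v$ in $\vartheta$, and put $u=(v-\bar v,w)$. By \eqref{small}, $|u|\le C\alpha$. On each half circle,
\[
\int_0^\pi|u|^2d\vartheta\le C\int_0^\pi|\partial_\vartheta V|^2d\vartheta+C|w|^2\big|_{\vartheta=0}.
\]
Since $\kappa\tilde\rho\ge1$, every weight $h(\tilde x',\tilde\rho)\ge0$ satisfies
\begin{equation}\label{poinc}
\int_{\mathcal A}h\,\tilde\rho^{-2}|u|^2\le C\int_{\mathcal A}h\,d\mu^t_V .
\end{equation}
Test the inequality $|\Delta(v,w)|\le C(|\nabla V|^2+|V_t|)$ with $\psi^2u$, using the boundary conditions in \eqref{vw}. The function $\psi^2(v-\bar v)$ has zero angular mean, so its gradient is $L^2$-orthogonal to $\nabla\bar v$. We obtain
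\[
\int\psi^2|\nabla u|^2+\kappa\int_{\partial H}\psi^2|w|^2\le C\int|\nabla\psi|^2|u|^2+C\int\psi^2(|\nabla V|^2+|V_t|)|u| .
\]
Now $\tilde\rho^2|\nabla\psi|^2\le C(\tilde\rho/s+\mathbf 1_{\{\tilde\rho<2s/K\}})$ on $\mathcal A$, and $|V_t||u|\le s|V_t|^2+s\tilde\rho^{-2}|u|^2$. Hence \eqref{poinc} and $|u|\le C\alpha$ give
\begin{equation}\label{ang}
\int\psi^2\tilde\rho^{-2}|\partial_\vartheta V|^2+\kappa\int_{\partial H}\psi^2F(V)\le C\mathcal E .
\end{equation}

\noindent\underline{Step 3: Radial energy.} Let $\chi(r)=\int_r^\infty\zeta^2(r')\,dr'/r'$. Then $r\chi'=-\zeta^2$, and
\[
0\le\chi(r)\le\min\{\log K,\ \log_+(s/r)\}.
\]
The field $\xi=\phi^2\chi(\tilde\rho)\,\tilde z$ is tangent to $\partial H$. For this field \eqref{S} reads
\begin{multline*}
\int\phi^2\chi|\tilde\nabla'V|^2+\frac12\int\psi^2\Big(|\partial_{\tilde\rho}V|^2-\tilde\rho^{-2}|\partial_\vartheta V|^2-|\tilde\nabla'V|^2\Big)+\kappa\int_{\partial H}(\phi^2\chi-\psi^2)F(V)\\
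=2\int\phi\chi\tilde\rho\,\partial_{\nabla\phi}V\cdot\partial_{\tilde\rho}V+\int\phi^2\chi\tilde\rho\,V_t\cdot\partial_{\tilde\rho}V .
\end{multline*}
The two terms on the left that contain $\chi$ are non-negative. They are the only ones there that see the core $\{\tilde\rho<s/K\}$, where we have no smallness. The first term on the right is at most
\[
\int\phi^2\chi|\tilde\nabla'V|^2+C\int_{\mathcal C}\chi\,\frac{\tilde\rho^2}{s^2}\,d\mu^t_V,
\]
and the first of these two integrals cancels against the left hand side. For the second, note that $\chi\tilde\rho\le s$. Where $\tilde\rho\le2\rho$ we thus have $\chi\tilde\rho^2/s^2\le2\rho/s$. Elsewhere $\tilde\rho\le2|g-\ell|$, so $\chi\tilde\rho^2/s^2\le4\log K\,|g-\ell|^2/s^2$. The term with $V_t$ is at most $s\int_{\mathcal C}(|V_t|^2+|\nabla V|^2)$. Together with \eqref{ang}, this gives $\int\psi^2|\partial_{\tilde\rho}V|^2\le C\mathcal E$, and \eqref{local} follows.

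\smallskip
\noindent\underline{Step 4: Summation.} Integrate \eqref{local} over $\mathcal R$ against $d\mathfrak m=s^{-m}dc\,ds$, and exchange the integrals.

Suppose that $X$ satisfies $x'\in G'$ and $\varrho(x')\le\rho\le1/K$. All $(c,s)$ with $|c-x'|<s/3$ and $3\rho<s<K\rho/3$ lie in $\mathcal R$ and have $\psi(X)=1$. On the left hand side $X$ therefore receives a weight of at least $C^{-1}\log K$.

On the right hand side, fix any $X\in B_{10}$ and integrate over those $(c,s)\in\mathcal R$ for which $X\in\mathcal C$. They satisfy $|c-x'|<2s$ and $\rho/2<s<1$. Each of the first three terms of $q$ has integral at most $C$, and $\mathbf 1_{\mathcal A}$ has integral at most $C\log K$. For the last term of $q$, let $x^*$ be a point of the closed set $\{S\le\alpha\}$ nearest to $x'$. Then $|x'-x^*|<3s$, so $|c-x^*|<5s$, and
\[
|g-\ell_{c,s}|(x')\le|g-\ell_{c,s}|(x^*)+C\alpha|x'-x^*| .
\]
Consequently
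\[
\int\frac{|g-\ell_{c,s}|^2(x')}{s^2}\,d\mathfrak m\le2S(x^*)+C\alpha^2\int_{s>|x'-x^*|/3}|x'-x^*|^2\,\frac{ds}{s^3}\le C\alpha .
\]
If $\alpha_K\log K\le1$, the integral of $q$ is thus at most $C$. Dividing by $\log K$ proves the lemma.
\end{proof}

Bubbles live where the scale invariant quantity $y|\nabla V|$ is not small. We now show that the complement carries no energy.

\begin{prop}\label{noneck}
Let $(V_k)$ be flat, let $\delta_k\to0$, and put $\mathcal N_k=\{y|\nabla V_k|\le\delta_k\}$. Then $\mu_{V_k}\lfloor\mathcal N_k\rightharpoonup0$.
\end{prop}

\begin{proof}
Pass to a subsequence with profile $\sigma$ and with $\mu_{V_k}\lfloor\mathcal N_k\rightharpoonup\nu_0$. Away from the planes $\{z=z_i\}$, the gradients are locally bounded and $\kappa_kF(V_k)\to0$. Treating $y<\sqrt{\delta_k}$ and $y\ge\sqrt{\delta_k}$ separately, we see that $\nu_0$ vanishes there.

We argue by induction on the least integer $j\ge0$ such that all atoms of $\sigma$ have mass at most $j\epsilon_1/3$. The case $j=0$ has just been settled. Let $j\ge1$ and suppose that $\nu_0\ne0$. On one of the planes, $\nu_0$ has a bounded density with respect to $dp$ which is positive at some Lebesgue point. Rescale slowly at this point. We may then assume that $\sigma=\theta\delta_0$ with $\epsilon_1\le\theta\le j\epsilon_1/3$, and that $\nu_0$ is a positive multiple of $dp\times\delta_0$. To reach a contradiction, it suffices to prove
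\begin{equation}\label{goal}
\mu_{V_k}\big(\mathcal N_k\cap(P_1\times D_1)\big)\to0 .
\end{equation}
Apply Lemma \ref{good} with $b=\theta-\epsilon_1/3$. Note that $2b>\theta$.

\smallskip
\noindent\underline{Step 1: A Lipschitz graph.} We claim that for each $\alpha>0$ and all large $k$,
\begin{equation}\label{lip}
|\gamma_k(p)-\gamma_k(\hat p)|\le3r_k(p)+3r_k(\hat p)+\alpha\,d(p,\hat p)\qquad\text{for all }p,\hat p\in G_k .
\end{equation}
Suppose that this fails for $p_k,\hat p_k$. Rescale at $(p_k,\gamma_k(p_k))$ by $s_k=|\gamma_k(p_k)-\gamma_k(\hat p_k)|$, which tends to $0$. The point $\hat p_k$ stays at bounded distance. By Lemma \ref{profile}(ii), the resulting profile has mass at most $\theta$. On the other hand, it gives mass at least $b$ to $\overline{D_{1/3}}$ and to one of $\overline{D_{1/3}(\pm1)}$. This follows from the definition of $r_k$ when $r_k/s_k$ has a positive limit, and from Lemmas \ref{good}(iii) and \ref{profile}(ii) when $r_k/s_k\to0$. Since $2b>\theta$, this is impossible.

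Hence \eqref{lip} holds with some $\alpha=\alpha_k\to0$. The function
\[
g_k(p)=\inf_{\hat p\in G_k}\big(\gamma_k(\hat p)+3r_k(\hat p)+\alpha_kd(p,\hat p)\big)
\]
is $\alpha_k$-Lipschitz, and $|g_k-\gamma_k|\le3r_k$ on $G_k$. Put $\rho_k=|z-(g_k(p),0)|$.

\smallskip
\noindent\underline{Step 2: The core.} Fix $A>1$. By Lemma \ref{good}(iii), the induction hypothesis applies to the rescalings at $(p_k,\gamma_k(p_k))$ by $r_k(p_k)$, for any $p_k\in G_k$. The sets $\mathcal N_k$ are scale invariant, so
\[
\sup_{p\in G_k}\ r_k(p)^{-m-1}\,\mu_{V_k}\Big(\mathcal N_k\cap\big(P_{4r_k(p)}(p)\times D_{(2A+5)r_k(p)}(\gamma_k(p))\big)\Big)\to0 .
\]
By Vitali's lemma there are points $p_i\in G_k$, with $P_{r_k(p_i)}(p_i)$ disjoint, such that each $p\in G_k$ satisfies $r_k(p)\le2r_k(p_i)$ and $d(p,p_i)\le3r_k(p_i)$ for some $i$. Then $|g_k(p)-\gamma_k(p_i)|\le4r_k(p_i)$ and $\sum_ir_k(p_i)^{m+1}\le C$. Therefore
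\begin{equation}\label{core}
\mu_{V_k}\big(\mathcal N_k\cap\{p\in G_k,\ \rho_k\le Ar_k(p)\}\big)\to0 .
\end{equation}
The same is then true with $A=A_k\to\infty$ slowly.

\smallskip
\noindent\underline{Step 3: The neck.} Let $p_k\in G_k$ and $A_kr_k(p_k)<s_k<1$, and rescale at $(p_k,g_k(p_k))$ by $s_k$. By Lemmas \ref{profile}(ii) and \ref{good}(iii), any profile has mass at most $\theta$ and has an atom of mass at least $b$ at the origin. The remaining mass is less than $\epsilon_1$. By Lemma \ref{profile}(i), $s_k\kappa_k\to\infty$, and the rescalings converge in $C^1_{loc}(\{z\ne0\})$ to a point of $N$.

Fix $K$. It follows that the hypotheses of Lemma \ref{neck} hold at every time $|t|<1$, for the time slices of $g_k$, $G_k$ and $\varrho=A_kr_k$, with a number $\alpha$ that tends to $0$ as $k\to\infty$. We integrate its conclusion in $t$ and use (F1) and (F2). This gives Borel sets $G'_k\subset G_k$ with $|P_1\setminus G_k'|\to0$ and
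\[
\limsup_{k\to\infty}\ \mu_{V_k}\big(\{p\in G'_k,\ A_kr_k(p)\le\rho_k\le1/K\}\big)\le\frac C{\log K}.
\]
In $P_1\times D_1$, the energy of $\{\rho_k>1/K\}$ tends to zero because $\sigma=\theta\delta_0$. The energy of $\{p\notin G'_k\}$ tends to zero by Lemma \ref{good}(i). Combining these facts with \eqref{core} and letting $K\to\infty$ gives \eqref{goal}.
\end{proof}

\begin{prop}\label{flat}
Let $(V_k)$ be flat with profile $\theta\delta_0$, $\theta>0$. Along a subsequence there are $p_k\in P_1$, $a^j_k\to0$, $\lambda^j_k\to0$ and bubbles $\omega_j$, for $1\le j\le J\le\theta/\epsilon_1$, such that the rescalings at $(p_k,a^j_k)$ by $\lambda^j_k$ satisfy (a)--(c) of Definition \ref{split} with $e=e_m$.
\end{prop}

\begin{proof}
Put $n_{k,\delta}(p)=\mu^p_k(D_1\cap\{y|\nabla V_k|\le\delta\})$. By Proposition \ref{noneck}, there are $\delta_i\downarrow0$ with $\limsup_k\int_{P_1}n_{k,\delta_i}\le4^{-i}$. Chebyshev's inequality, Lemma \ref{good} and a diagonal argument give $p_k\in G_k$ such that
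\begin{equation}\label{slice}
\mu_k^{p_k}(D_1)\to\theta,\qquad\lim_{\delta\to0}\limsup_{k\to\infty}n_{k,\delta}(p_k)=0 .
\end{equation}
Call a sequence $z_k=(a_k,\lambda_k)\in D_1$, with $\lambda_k>0$, \emph{active} if the rescalings at $(p_k,a_k)$ by $\lambda_k$ converge to a bubble in the sense of Lemma \ref{profile}. Active sequences tend to $0$, by Lemma \ref{profile}(ii). The convergence is smooth in $H\times\R$, because the maps are bounded and caloric there. Hence any sequence with $\liminf\lambda_k|\nabla V_k(p_k,z_k)|>0$ has an active subsequence. Lemma \ref{good}(iii) with $b=\epsilon_1/2$ provides a first active sequence $z^1_k$. Its profile has no atoms, so the convergence is strong.

Give $\R^2_+$ the hyperbolic metric. Condition (b) says that the distance between $z^i_k$ and $z^j_k$ tends to infinity. Let $z_k^1,\dots,z_k^J$ be active sequences with this property, and let $\mathcal B^j_k(A)$ be the hyperbolic disc of radius $A$ about $z^j_k$. For large $k$ these discs are disjoint and lie in $D_1$. Smooth convergence gives
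\[
\lim_{A\to\infty}\lim_{k\to\infty}\mu^{p_k}_k(\mathcal B^j_k(A))=E(\omega_j).
\]
Thus $J\epsilon_1\le\sum_jE(\omega_j)\le\theta$. Passing to subsequences finitely many times, we may take the family to be maximal. Then for every $\delta>0$ there is $A$ such that, for large $k$, the discs $\mathcal B^j_k(A)$ cover $D_1\cap\{y|\nabla V_k(p_k,\cdot)|>\delta\}$. Otherwise we could add another active sequence. By \eqref{slice}, $\theta\le\sum_jE(\omega_j)$.
\end{proof}

\section{The Energy Identity}

Let $Z_0=(X_0,t_0)$ with $X_0\in\partial H$, and let $r_i\downarrow0$. Put
\[
V_i(X,t)=U_{k_i}(X_0+r_iX,\,t_0+r_i^2t).
\]
Choose $k_i$ so large that $r_i\kappa_{k_i}\to\infty$, and that the measures $\mu_{V_i}$, $|\partial_tV_i|^2dXdt$ and $\mu^t_{V_i}$ (for rational $t$) are weakly asymptotic to the corresponding rescalings of $\mu$, $\tilde\eta$ and $\mu^{t_0+r_i^2t}$. We call $(V_i)$ a \emph{blow-up at} $Z_0$. By \eqref{Morrey} it satisfies (F1), and by \eqref{LE} the derivatives $\partial_tV_i$ are bounded in $L^2_{loc}$. The bound \eqref{Morrey} also controls the tails of all Gaussian integrals below.

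Suppose that, after a rotation of $\partial H$, a blow-up satisfies (F2) on one of the sets $\{t<0\}$, $\{t>0\}$, and that $\mu_{V_i}\rightharpoonup\theta\,\Ha^{m-1}\lfloor\{z=0\}\,dt$ there. Translating time slowly towards infinity gives a flat sequence with profile $\theta\delta_0$. By Proposition \ref{flat}, $\theta$ then splits into bubbles at $Z_0$.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $t>0$.

\smallskip
\noindent\underline{Step 1: The dissipation near time $t$.} Let $I_r=\{s:0<|s-t|<r^2\}$. We claim that
\begin{equation}\label{diss}
r^{1-m}\,\tilde\eta(B_r(X)\times I_r)\to0\quad\text{as }r\to0,\qquad\text{for $\Ha^{m-1}$-almost every }X\in\partial H .
\end{equation}
Consider the points of $B_R$ at which the upper limit exceeds $c>0$. By Vitali's lemma, their Hausdorff pre-measure at scale $10\delta$ is at most $Cc^{-1}\tilde\eta(B_{R+1}\times I_\delta)$. This tends to $0$ with $\delta$, because the sets $I_\delta$ decrease to the empty set.

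Passing to the limit in \eqref{E} gives, for $s<t$ and $\mathcal K=\spt\phi\times[s,t)$,
\[
\Big|\int\phi\,d\mu^{t-}-\int\phi\,d\mu^s\Big|\le\|\phi\|_\infty\,\tilde\eta(\mathcal K)+C\|\nabla\phi\|_\infty\,\tilde\eta(\mathcal K)^{1/2}\mu(\mathcal K)^{1/2}.
\]
The analogous bound holds for $\mu^{t+}$ and $s>t$. Let $X$ satisfy \eqref{diss}. For each fixed $s>0$, the measures $\mu^{t\pm}$ and $\mu^{t\pm r^2s}$, dilated about $X$ by $1/r$ and multiplied by $r^{1-m}$, then have the same limits as $r\to0$.

Passing to the limit in \eqref{E} on short intervals around $t$ also shows that $\mu^{t-}-\mu^{t+}$ is the restriction of $\tilde\eta$ to time $t$. This is also the restriction of $\eta$. Thus $\mu^{t+}\le\mu^{t-}$, and (iii) will follow from (i).

\smallskip
\noindent\underline{Step 2: Rectifiability.} Let $X\in\Sigma^t$ satisfy \eqref{diss}, and let $\mu_*$ be any limit of the above dilations of $\mu^{t-}$. By Step 1 and the definition of $\Theta$,
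\[
\int e^{-|Y|^2/4s}\,d\mu_*(Y)=\Theta(X,t)\,(4\pi s)^{(m-1)/2}\qquad\text{for all }s>0 .
\]
Uniqueness of the Laplace transform gives $\mu_*(B_r)=\Theta(X,t)\,b_{m-1}r^{m-1}$, where $b_n$ is the volume of the unit ball of $\R^n$. So the $(m-1)$-dimensional density of $\mu^{t-}$ exists and equals $\Theta$ at $\Ha^{m-1}$-almost every point of $\Sigma^t$.

Since $\Theta$ is bounded below on $\Sigma$, the set $\Sigma^t$ has locally finite $\Ha^{m-1}$ measure. By \eqref{Morrey}, $\mu^{t-}\lfloor\Sigma^t\ll\Ha^{m-1}$. The density theorems and Preiss' theorem now show that $\Sigma^t$ is rectifiable and that $\mu^{t-}\lfloor\Sigma^t=\Theta\,\Ha^{m-1}\lfloor\Sigma^t$. With \eqref{off} and $\mu^{t+}\le\mu^{t-}$, this proves (i).

\smallskip
\noindent\underline{Step 3: Bubbles.} At $\Ha^{m-1}$-almost every $X\in\Sigma^t$, \eqref{diss} holds and the dilations of $\mu^{t\pm}$ converge to $\theta^\pm(X)\,\Ha^{m-1}\lfloor T_X\Sigma^t$. Rotate so that $T_X\Sigma^t=\{z=0\}$, and take a blow-up at $(X,t)$. At non-zero times $\partial_tV_i\to0$ in $L^2_{loc}$. By Step 1, the energy converges to $\theta^+(X)\,\Ha^{m-1}\lfloor\{z=0\}$ at positive times, and to $\theta^-(X)\,\Ha^{m-1}\lfloor\{z=0\}$ at negative times. For $\phi\ge0$, the identity \eqref{S} with $\xi=\phi z$ gives
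\[
\int\phi|\nabla'V_i|^2\le C\int|z||\nabla\phi|\,d\mu^s_{V_i}+\int\phi|z||\partial_tV_i||\nabla V_i| .
\]
After integration over a compact interval of non-zero times $s$, the right hand side tends to $0$. So (F2) holds both for negative and for positive times, and (ii) follows. The last assertion of the theorem holds because $\mu^t=\mu^{t-}$ for all but countably many $t$.
\end{proof}

\section{The Exceptional Set in Higher Dimensions}

The first two parts of Theorem \ref{sharp} combine Proposition \ref{flat} with dimension reduction, in the manner of \cite{Wh,LW1,DHS}. Let $\mathcal P^\beta$ denote the parabolic Hausdorff measure and $\mathcal P^\beta_\infty$ the corresponding content. On a time slice $\mathcal P^\beta$ is comparable to $\Ha^\beta$.

\begin{proof}[Proof of Theorem \ref{sharp}(i) and (ii)]
Let $A$ be the exceptional set, and suppose that $\mathcal P^\beta(A)>0$. Here $\beta>m-2$ and $A$ lies in one time slice in case (i), and $\beta>m-1$ in case (ii).

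\smallskip
\noindent\underline{Step 1: Symmetries of a blow-up.} Apply the upper density theorem for $\mathcal P^\beta_\infty$ to each of the sets $A\cap\{\Theta\ge c\}$, $c\in\mathbb Q$. We find $Z_0\in A$, $c_i\uparrow\Theta(Z_0)$ and $r_i\downarrow0$ such that the part of $A\cap\{\Theta\ge c_i\}$ within parabolic distance $r_i$ of $Z_0$ has content at least $C^{-1}r_i^\beta$. After rescaling by $r_i$, the closures of these sets subconverge to a compact set $A_\infty\subset\partial H\times[-1,1]$ with $\mathcal P^\beta_\infty(A_\infty)>0$. Let $(V_i)$ be a blow-up at $Z_0$ with radii $r_i$.

Each $(Y,s)\in A_\infty\cup\{0\}$ is a limit of rescaled points $Z_i$ with $\Theta(Z_i)\ge c_i$. For $t<s$ and small $r$, monotonicity gives
\[
c_i-o(1)\le\int\phi^2\G_{Z_i}\,d\mu^{t_0+r_i^2t}\le\int\phi^2\G_{Z_0}\,d\mu^{t_0-r^2}+Cr^2+o(1).
\]
So the Gaussian integrals of $V_i$ centred at $(Y,s)$ tend to $\Theta(Z_0)$ at all rational times $t<s$. By Lemma \ref{mono},
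\begin{equation}\label{self}
(X-Y)\cdot\nabla V_i+2(t-s)\partial_tV_i\to0\quad\text{in }L^2_{loc}(\{t<s\}),
\end{equation}
and the potential energy tends to zero locally in $\{t<0\}$. Let $\mathcal W\subset\R^m\times\R$ be the linear span of $A_\infty$, and let $\mathcal W'$ be its projection to $\R^m$. Subtracting the relations \eqref{self}, we get
\[
\partial_YV_i+2s\,\partial_tV_i\to0\quad\text{in }L^2_{loc}(\{t<-1\}),\qquad\text{for all }(Y,s)\in\mathcal W .
\]
Now replace $r_i$ by $R_ir_i$, with $R_i\to\infty$ slowly. This gives another blow-up at $Z_0$, which has the same properties with respect to the centre $(0,0)$. In the last relation $s$ is replaced by $s/R_i$, while $\partial_tV_i$ stays bounded in $L^2_{loc}$. Hence, on $\{t<0\}$,
\[
\partial_YV_i\to0\quad\text{for all }Y\in\mathcal W',\qquad\partial_tV_i\to0\quad\text{if }(0,1)\in\mathcal W .
\]
In case (i) we have $\dim\mathcal W'\ge m-1$. In case (ii), $\mathcal W$ has parabolic dimension at most $\dim\mathcal W+1$, so $\dim\mathcal W\ge m-1$. Thus either $\dim\mathcal W'\ge m-1$, or we are in case (ii) with $(0,1)\in\mathcal W$ and $\dim\mathcal W'=m-2$. Let $\mu_*$ be a limit of $\mu_{V_i}$ on $\{t<0\}$.

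\smallskip
\noindent\underline{Step 2: The case $\dim\mathcal W'\ge m-1$.} After a rotation, $\nabla'V_i\to0$. By \eqref{transl}, $\mu_*$ is invariant in $x'$. By (F1), it therefore has finite mass over bounded sets of $p$. Use \eqref{S} with $\xi=\phi(x')\chi(z/R)\,z$, where $\chi$ is a cut-off for $D_2$ equal to $1$ on $D_1$. By \eqref{self}, $z\cdot\nabla_zV_i+2t\partial_tV_i\to0$. For every compact interval $I\subset(-\infty,0)$ we obtain
\[
\limsup_{i\to\infty}\int_I\int2|t|\,\phi\,\chi(z/R)\,|\partial_tV_i|^2\le C\mu_*\big(\{x'\in\spt\phi,\ |z|\ge R,\ t\in I\}\big).
\]
The right hand side tends to $0$ as $R\to\infty$. Hence $\partial_tV_i\to0$, and $\mu_*=\Ha^{m-1}\times\sigma\,dt$ for a finite measure $\sigma$. Since $\int e^{-|z|^2/4|t|}d\sigma=\Theta(Z_0)$ for all $t<0$, we have $\sigma=\Theta(Z_0)\delta_0$. So $\Theta(Z_0)$ splits into bubbles. This contradicts $Z_0\in A$ in both cases.

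\smallskip
\noindent\underline{Step 3: The remaining case.} Now $\partial_tV_i$, $X\cdot\nabla V_i$ and the derivatives along $\mathcal W'=\R^{m-2}$ all tend to $0$. By \eqref{E} and \eqref{transl}, $\mu_*$ is static and invariant along $\mathcal W'$. The identity \eqref{S} with $\xi=\phi X$ gives $\int(X\cdot\nabla\phi+(m-1)\phi)\,d\mu_*^t=0$. In polar coordinates on $\overline{\R^3_+}$ this means
\[
\mu_*^t=\Ha^{m-2}\times dr\times\sigma_0,\qquad\Theta(Z_0)=\tfrac12|\sigma_0|,
\]
where $\sigma_0$ is a finite measure on the closed hemisphere.

As in Lemma \ref{profile}, small energy regularity and removal of singularities give $\sigma_0=\frac12|\nabla\omega_0|^2+\sum_l\theta_l\delta_{q_l}$. Here the $q_l$ are finitely many points of the equator, and $\omega_0$ is a harmonic map on the hemisphere with free boundary on $N$. After stereographic projection, $\omega_0$ is a constant or a bubble. Rescale slowly at the point $(0,q_l)$ and at time $-1$. There the radial direction is $q_l$, so after a rotation we get a flat sequence with profile $\theta_l\delta_0$. By Proposition \ref{flat}, each $\theta_l$ splits into bubbles at $Z_0$. Then $2\Theta(Z_0)=E(\omega_0)+\sum_l\theta_l$ has the required form, again contradicting $Z_0\in A$.
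\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(iii)]
Let $n\in\{2,3\}$, $N=\Sp^{n-1}$ and $F(p)=\frac14(1-|p|^2)^2$. On $\R^{n+1}_+$ consider $u_*(x,y)=x/(|X|+y)$. This map is $0$-homogeneous, has boundary values in $N$, and restricts to stereographic projection on the unit hemisphere. Its energy in $B_R$ is $c_nR^{n-1}$, where
\[
c_2=\pi,\qquad c_3=3\pi\int_0^{\pi/2}\tan^2\frac\varphi2\,d\varphi=3\pi\Big(2-\frac\pi2\Big).
\]
Minimize the energy with $\kappa=1$ on $B_R$ among $O(n)$-equivariant maps that equal $u_*$ on the curved part of the boundary. A minimizer is a static solution. It is bounded by $1$, by truncation, and it vanishes at the origin, by symmetry. By \eqref{S} with radial fields, its energy in $B_r$ divided by $r^{n-1}$ is non-decreasing, and hence is at most $c_n$. Letting $R\to\infty$, we obtain an entire solution $u$ with $u(0)=0$ and with energy at most $c_nr^{n-1}$ in every $B_r$.

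For $m\ge n$ let $U_k(X,t)=u(kX)$, extended trivially in the remaining $m-n$ variables. Then \eqref{hyp} holds with $\kappa_k=k$. On the set $\R^{m-n}\times\{0\}\times(0,\infty)$ we have $U_k=0\notin N$, so this set lies in $\Sigma$. On it, the energy bound gives $0<\Theta\le c_n/b_{n-1}$. For $n=2$ this reads $\Theta\le\pi/2$. For $n=3$ it reads $2\Theta\le12-3\pi<\pi$. Every bubble into a sphere has energy at least $\pi$. So (i) fails on an $(m-2)$-plane at every time when $n=2$, and (ii) fails on a set of parabolic dimension $m-1$ when $n=3$.
\end{proof}

\appendix
\section{Two Lemmas from Real Analysis}

The first lemma is the $L^2$ case of Dorronsoro's estimate \cite{Do}. The second is a form of Allard's strong constancy lemma \cite{Al}.

\begin{lem}\label{dor}
Let $g:\R^{m-1}\to\R$ be $\alpha$-Lipschitz. There are affine functions $\ell_{c,s}$, depending continuously on $(c,s)$, such that for $|c|\le2$ and $0<s<1$ we have $|\nabla\ell_{c,s}|\le C\alpha$, and $|g-\ell_{c,s}|\le C\alpha s$ on $\{|x'-c|<5s\}$. Moreover, the function
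\[
S(x')=\int_0^1\int_{|c-x'|<5s}\frac{|g(x')-\ell_{c,s}(x')|^2}{s^2}\,\frac{dc\,ds}{s^m}
\]
is lower semicontinuous, and $\int_{|x'|<1}S\le C\alpha^2$.
\end{lem}

\begin{proof}
For $m=1$ take $\ell_{c,s}=g$. Let $m\geq2$. After subtracting $g(0)$ and cutting off outside $\{|x'|<20\}$, we may assume that $g$ has compact support, is $C\alpha$-Lipschitz, and satisfies $\|\nabla g\|_{L^2}\le C\alpha$. Let $\varphi$ be a radial mollifier, and let $\ell_{c,s}$ be the first order Taylor polynomial of $g*\varphi_s$ at $c$. The pointwise bounds are immediate, and semicontinuity follows from Fatou's lemma. Writing $x'=c+sh$, Plancherel's theorem gives
\[
\int S\le C\int|\hat g(\xi)|^2\int_{|h|<5}\int_0^\infty\big|e^{ish\cdot\xi}-\hat\varphi(s\xi)(1+ish\cdot\xi)\big|^2\,\frac{ds}{s^3}\,dh\,d\xi .
\]
The squared multiplier is at most $C\min\{|s\xi|^4,1\}$. Hence the right hand side is at most $C\|\nabla g\|^2_{L^2}$.
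\end{proof}

\begin{lem}\label{const}
Let $f_k\ge0$ be smooth functions on a ball, converging as measures to a constant $\theta$. If $\nabla f_k=\dv A_k+b_k$ with $A_k,b_k\to0$ in $L^1$, then $f_k\to\theta$ in $L^1_{loc}$.
\end{lem}

\begin{proof}
For a cut-off $\phi$ we have $\nabla(\phi(f_k-\theta))=\dv(\phi A_k)+c_k$, where the $c_k$ are supported in $\spt\phi$, are bounded in $L^1$, and tend to $0$ as measures. Thus
\[
\phi(f_k-\theta)=\Delta^{-1}\dv\dv(\phi A_k)+\Delta^{-1}\dv c_k .
\]
The first term tends to $0$ in measure, by the Calder\'on--Zygmund weak $L^1$ estimate. The second tends to $0$ in $L^1_{loc}$, by compactness. Since $f_k\ge0$, it follows that $(\theta-f_k)_+\to0$ in $L^1_{loc}$. Together with $\int\phi(f_k-\theta)\to0$, this proves the lemma.
\end{proof}

\end{document}
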